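\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{{\mathbb R}} \newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}} \newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\xx}{{\mathbf x}} \newcommand{\pp}{{\mathbf p}}
\newcommand{\yy}{{\mathbf y}} \newcommand{\eins}{\mathbf 1}
\newcommand{\eps}{\varepsilon} \newcommand{\QED}{\hspace*{\fill}Q.E.D.}
\numberwithin{equation}{section}
\begin{document}

\title{\bf Finite statistics from the stress-energy tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theory of localizable charges admits sectors with infinite
statistics, which have no antiparticles. Their exclusion in four
dimensions has so far rested on an isolated mass shell. We exclude them
for theories with a self-adjoint stress-energy tensor whose infrared
dimension exceeds $\frac d2+1$, where $d$ is the spacetime dimension.
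The canonical value $d$ meets this condition for all $d\geq3$. Every
representation satisfying the DHR criterion is then a direct sum of
irreducible ones with finite statistics, and these are translation
covariant with positive energy. No mass gap, particle content or
conformal symmetry is required. In $d=2$, the continuum sectors of the
Virasoro algebra with $c=1$ show that the condition is sharp.
\\[2mm] PACS 11.10.Cd, 11.30.-j
\end{abstract}

\section{Introduction}
``Finite statistics'' is the property of a superselection charge which
guarantees that there is a conjugate charge. In four dimensions it means
that the charge obeys para-Bose or para-Fermi statistics of finite order.

The analysis of localizable charges by Doplicher, Haag and Roberts
(``DHR sectors'') \cite{DHR1,DHR2} leaves room for a third case,
infinite statistics. This case is usually removed by assumption. In
particular, the compact gauge group and the charged fields constructed in
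\cite{DR} account only for the sectors with finite statistics.

The assumption is known to be superfluous for sectors containing a
particle with an isolated mass shell \cite{F1,BF}; see \cite{BF2} for a
recent survey. On the other hand, it fails in massless two-dimensional
models \cite{F2}, notably for the continuum sectors of the stress-energy
tensor with $c=1$ \cite{RT,C}. Whether infinite statistics can be
excluded in four dimensions by a physically reasonable condition on the
observables is recorded as an open problem in \cite{C}. The methods of
\cite{F1,BF} do not reach it, since the rapid decay of correlations on
which they depend is lost when massless excitations are present.

In this letter we show that the existence of a stress-energy tensor $T$
with a mild infrared bound is such a condition. Let $s=d-1$ be the number
of space dimensions, and suppose that the spectral weight of the vacuum
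two-point function of $T$ at energies below $E$ is $O(E^{2\Delta})$ as
$E\to0$. We require
$$\Delta>\frac{s+3}2 .$$
The canonical value for a massless theory is $\Delta=s+1$, which
satisfies this precisely when $s\geq2$. All hypotheses concern the vacuum
sector. Of the charged representation we assume only the DHR criterion.

The method has some resemblance to the treatment of the continuum sectors by
Rehren and Tuneke \cite{RT}. Following Fredenhagen \cite{F2}, they write
a charged state as $\omega_0\circ\chi$, with $\omega_0$ the vacuum and
$\chi$ a positive map. They produce $\chi$ by letting the parameter of a
global symmetry depend on the position, and they recognize the sector
from an energy spectrum. None of these steps presupposes finite
statistics. We work with the translations rather than an internal
symmetry. Position dependent translations, generated by $T$, pull a
neutral pair of charges apart and yield positive maps $\chi_k$. We prove
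that the states $\omega_0\circ\chi_k$, which describe the charge left
behind, converge in norm on every local algebra. The energy distribution
of the pair then cannot escape to infinity, as it would have to if the
statistics were infinite.

\section{Finite statistics for $\Delta>\frac{s+3}2$}
Let $s\geq1$. For $x=(x^0,\xx)\in\RR^{1+s}$ put $\|x\|=|x^0|+|\xx|$, and
call $x$ spatial if $x^0=0$. Double cones are the translates of the sets
$O_r=\{x:\|x\|<r\}$. We consider an isotonous net of von Neumann algebras
$A(O)$, indexed by double cones, whose quasilocal algebra $A$ acts
irreducibly on the vacuum Hilbert space. It is covariant under the
translations $\alpha_x=\Ad U(x)$, where $U(x)=e^{iPx}$ has spectrum in
the closed forward light cone $V_+$. The invariant unit vector $\Omega$
is unique up to a phase, and $\omega_0=(\Omega,\,\cdot\,\Omega)$. As in
\cite{DHR1} we assume Haag duality $A(O)=A(O')'$, where $A(O')$ is
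generated by the algebras of the double cones spacelike to $O$. We also
assume the Borchers property: a nonzero projection in $A(O)$ is the range
projection of an isometry in $A(\tilde O)$ whenever
$\overline O\subset\tilde O$.

An endomorphism $\rho$ of $A$ is localized in $O$ if it is trivial on
$A(O')$. It is a DHR endomorphism if it is localized in some double cone
and has a unitarily equivalent copy localized in any other. The
representations satisfying the DHR criterion are those equivalent to DHR
endomorphisms. We write $\rho_x=\alpha_x\circ\rho\circ\alpha_{-x}$, and
$(\sigma,\rho)$ for the space of operators $V$ with
$V\sigma(\cdot)=\rho(\cdot)V$. The following facts are taken from
\cite{DHR1}, and from \cite{FRS} for low dimensions.

(i) DHR endomorphisms are normal on every $A(O)$. Those localized in $O$
map $A(O)$ into itself, and their intertwiners lie in $A(O)$. Every
nonzero projection in $\rho(A)'$ equals $VV^*$ for some DHR endomorphism
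$\sigma$ and some isometry $V\in(\sigma,\rho)$.

(ii) Let $z$ be a unitary such that $\Ad z\circ\rho$ is localized
spacelike to $\rho$ (to its right, if $s=1$). The statistics operator
$\eps_\rho=\rho(z^*)z$ does not depend on $z$ and commutes with
$\rho^2(A)$.

(iii) Let $s\geq2$ and $V_i\in(\sigma_i,\rho_i)$. If $\sigma_1$ is
localized spacelike to $\sigma_2$, and $\rho_1$ to $\rho_2$, then
$V_1\sigma_1(V_2)=V_2\sigma_2(V_1)$.

A left inverse of $\rho$ is a unital completely positive map
$\phi:A\to A$ with $\phi(\rho(a)m\rho(b))=a\phi(m)b$. By (ii),
\begin{equation}\label{lambda}
\lambda:=\phi(\eps_\rho)\in\rho(A)',\qquad\phi(z)=z\lambda .
\end{equation}
An irreducible $\rho$ has finite statistics if the number $\lambda$ is
nonzero for some left inverse. Its statistical dimension is then
$1/|\lambda|$.

We turn to the stress-energy tensor. Only the densities of energy and
momentum are needed. We write $T(f)=\int T_{0\mu}(x)f^\mu(x)\,dx$, where
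$f$ is a smooth real vector field of compact support. Fix real smooth
functions $h$ on $\RR$ and $g$ on $\RR^s$, such that $h$ has support in
$(-1,1)$ and integral $1$, while $g$ has support in $|\xx|<2$ and equals
$1$ for $|\xx|\leq1$. For a vector $e$ with $\|e\|=1$ let
$$f_{e,R,L}(x)=e\;R^{-1}h(x^0/R)\,g(\xx/L).$$
Thus $T(f_{e,R,L})$ measures a component of the energy-momentum in a ball
of radius $L$, averaged over a time $R$. Our hypotheses are as follows.

\vskip2mm
(T1) The operators $T(f)$ are linear in $f$, translation covariant, and
essentially self-adjoint on a common translation invariant domain
containing $\Omega$. If $f$ has support in $O$, then
$\exp iT(f)\in A(O)$.

\vskip1mm
(T2) They generate the translations locally: for $x=te$, the unitary
$$W_{R,L}(x)=\exp itT(f_{e,R,L})$$
implements $\alpha_x$ on $A(O_r)$ whenever $r+\|x\|+R\leq L$.

\vskip1mm
(T3) The distribution $f\mapsto T(f)\Omega$ is tempered. The trace of the
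Fourier transform of the matrix of two-point functions is then a tempered
positive measure $\mu$ on $V_+$, and we require
$$\mu(0<p^0\leq E)=O(E^{2\Delta})\quad(E\to0)\qquad\hbox{with}\qquad
\delta:=\Delta-\frac{s+3}2>0 .$$

These conditions are discussed in Sect.\ 3. Let $P_E$ be the spectral
projection of the Hamiltonian for the interval $(E/2,E]$. We shall use
(T3) in the form
\begin{equation}\label{T3}
\|P_ET(f)\Omega\|\leq CE^\Delta(1+E)^n\sup_{p^0>E/2}|\hat f(p)|
\qquad(E>0),
\end{equation}
with fixed $C$ and $n$.

Condition (T2) speaks only of observables. We begin by showing that the
same unitaries also move charges. (For chiral theories, covariance of
representations is obtained from local implementers in \cite{DFK}.)

\vskip2mm{\bf 2.1.~Lemma:} Let $\rho$ be a DHR endomorphism localized in
$O_R$, and $\|x\|\leq R$. Put $W=\alpha_a(W_{R,L}(x))$, with $a$ spatial
and $L\geq7R+\|a\|$. Then $z_x:=W\rho(W^*)$ is independent of $a$ and
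$L$, lies in $A(O_{6R})$, and
\begin{equation}\label{move}
\Ad W\circ\rho\circ\Ad W^*=\Ad z_x\circ\rho=\rho_x .
\end{equation}
The map $t\mapsto z_{te}$ is strongly continuous, with $z_0=\eins$.
If $y$ is spatial and $u\in(\rho,\rho_y)$, then
\begin{equation}\label{nat}
\alpha_x(u)=\alpha_y(z_x)\,u\,z_x^* .
\end{equation}

{\it Proof:} Let $x=te$, let $f$ be the translate of $f_{e,R,L}$ by $a$,
and let $f_1=f_{e,R,2R}$. The support of $f_1$ lies in $O_{5R}$. The
support of $f-f_1$ is a compact subset of $\{|x^0|<R,\ |\xx|\geq2R\}$.
Hence $f-f_1$ is a finite sum of test functions supported in double cones
spacelike to $O_R$. By (T1), the Trotter product formula applies to any
sum of test functions. It shows that $v=\exp itT(f-f_1)$ belongs to the
von Neumann algebra generated by the algebras of these double cones.
Since $\rho$ is locally normal, $\rho(v)=v$.

Put $W(t')=\exp it'T(f)$ and $q_n=\exp i\frac tnT(f_1)\in A(O_{5R})$. By
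(T2), $W(t')$ implements $\alpha_{t'e}$ on $A(O_{5R})$ for $|t'|\leq R$.
The Trotter formula gives the strong limits
$$c:=Wv^*=\lim_nW(t)\big(W(-t/n)\,q_n\big)^n
=\lim_n\prod_{j=1}^n\alpha_{(1-j/n)x}(q_n),$$
with $j$ increasing from left to right. So $c$ lies in $A(O_{6R})$ and
does not depend on $a$ and $L$. The same is then true of
$z_x=cv\rho(v^*c^*)=c\rho(c^*)$.

The first equality in (\ref{move}) follows from the definition of $z_x$.
To get the second, evaluate the left side on a local operator and take
$L$ so large that (T2) applies to both adjoint actions. The continuity
follows from the local normality of $\rho$.

For (\ref{nat}), take $a=0$ and $L\geq7R+\|y\|$ so large that
$WuW^*=\alpha_x(u)$. The independence of $a$, applied to $a=-y$, says
that $W\rho_y(W^*)=\alpha_y(z_x)$. Hence
$\alpha_y(z_x)uz_x^*=W\rho_y(W^*)\,u\,\rho(W)W^*=WuW^*$. \QED

\vskip2mm
From now on $\rho$ is a DHR endomorphism, possibly reducible, localized
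in $O_r$ with $r\geq1$. We move it away in steps proportional to the
distance already reached. Let $e_1$ be the spatial unit vector along the
first axis, and put
$$R_k=\Big(\frac{21}{20}\Big)^kr,\qquad y_k=20R_k\,e_1,\qquad
w_k(t)=\alpha_{y_k}\big(W_{R_k,7R_k}(te_1)\big)\quad(0\leq t\leq R_k).$$
Then $y_{k+1}=y_k+R_ke_1$. The unitary $w_k(t)$ is localized in
$O_{15R_k}+y_k$, which is spacelike to $O_{R_k}$. So conjugation with
$\Ad w_k(t)$ leaves $\rho$ unchanged, while by (\ref{move}) it takes
$\rho_{y_k}$ to $\rho_{y_k+te_1}$. Lemma 2.1, with a large $R$, also
provides a unitary $u_0\in(\rho,\rho_{y_0})$. We can therefore define
recursively
\begin{equation}\label{uk}
u_k(t)=w_k(t)\,u_k\,w_k(t)^*\in(\rho,\rho_{y_k+te_1}),\qquad
u_{k+1}=u_k(R_k).
\end{equation}
The positive maps and states announced in the introduction are
$$\chi_k=\Ad u_k,\qquad\omega_k'=\omega_0\circ\chi_k .$$

The generator of $w_k(t)$ creates from the vacuum mainly energies of
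order $1/R_k$. We need to know that $\chi_k(m)$, for a fixed local $m$,
creates little at such energies. This is not obvious, because $\chi_k(m)$
extends over the whole distance $\|y_k\|$. It is true because, for
$s\geq2$, only its two ends are felt in commutators. The argument is a
sum rule of the kind familiar from the cluster and Goldstone theorems
\cite{AHR,KRS}, cf.\ also \cite{B}.

\vskip2mm{\bf 2.2.~Lemma:} Let $\ell\geq r$ and $m=m^*\in A(O_\ell)$. Let
$y$ be spatial, $u\in(\rho,\rho_y)$ unitary, and $b=umu^*$. Then
$$\|P_E\,b\,\Omega\|\leq C_\ell\,E^{(s-1)/2}\,\|m\|\qquad(E>0),$$
where $C_\ell$ depends only on $\ell$ and $s$.\vskip2mm

{\it Proof:} The bound is trivial if $s=1$ or $E>1$. Let $s\geq2$ and
$E\leq1$. Let $S\subset\RR^s$ be the union of the closed balls of radius
$2\ell+1$ around $0$, $\yy$ and $-\yy$. Its volume $|S|$ is bounded
independently of $y$.

If $|x^0|\leq1$ and $\xx\notin S$, then $O_\ell\cup(O_\ell+y)$ is
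spacelike to its translate by $x$. In this case $m$ commutes with
$\alpha_x(m)$. The unitary $u$ commutes with $\alpha_x(m)$, on which both
$\rho$ and $\rho_y$ act trivially, and likewise $\alpha_x(u)$ commutes
with $m$. Applying (iii) to $\eins\in(\rho,\rho)$ and
$\alpha_x(u)\in(\rho_x,\rho_{x+y})$ gives
$\rho(\alpha_x(u))=\alpha_x(u)$. In the same way $\rho_x(u)=u$. Applying
(iii) to $u$ and $\alpha_x(u)$ now shows that these commute. Altogether,
$[b,\alpha_x(b)]=0$.

Let $\nu$ be the energy-momentum spectral measure of the vector
$b\Omega$, so that
$$\omega_0([b,\alpha_x(b)])=2i\int\sin(p^0x^0-\pp\xx)\,d\nu(p).$$
We integrate this against ${\rm sign}(x^0)/4i$ over $|x^0|\leq1$. With
$\kappa(p^0)=(1-\cos p^0)/p^0\in[0,1]$, the result is the function
$$D(\xx)=\int\kappa(p^0)\cos(\pp\xx)\,d\nu(p).$$
It vanishes outside $S$ and is bounded by $\|m\|^2$. Integrating $D$
against the Gaussian $(E^2/2\pi)^{s/2}\exp(-E^2|\xx|^2/2)$, we find
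$$\int\kappa(p^0)\exp(-|\pp|^2/2E^2)\,d\nu(p)\leq E^s\,|S|\,\|m\|^2 .$$
The integrand is nonnegative. For $E/2<p^0\leq E$ it is at least $E/12$,
because there $\kappa(p^0)\geq p^0/3$ and $|\pp|\leq p^0$. Hence
$\|P_Eb\Omega\|^2\leq12\,|S|\,E^{s-1}\|m\|^2$. \QED

\vskip2mm
We can now control the change of the state in each step. To obtain a
limit state by integrating a derivative with respect to the position of a
charge is the strategy of \cite{F1,BF}. There the derivative is small
because of the mass shell. Here it is small because of (T3) and Lemma 2.2.

\vskip2mm{\bf 2.3.~Proposition:} The states $\omega_k'$ converge to a
locally normal state $\psi$ on $A$. For $r\leq\ell\leq R_k$,
$$\big\|(\omega_k'-\psi)\vert_{A(O_\ell)}\big\|\leq
C'_\ell\,R_k^{-\delta},$$
with a constant $C_\ell'$ that does not depend on $\rho$.\vskip2mm

{\it Proof:} Let $m=m^*\in A(O_\ell)$ with $\|m\|\leq1$, and write
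$R=R_k$. Since $w_k(t)$ commutes with $m$,
$$b(t):=u_k(t)\,m\,u_k(t)^*=w_k(t)\,b(0)\,w_k(t)^* .$$
The vacuum lies in the domain of the generator of $w_k(t)$, which maps it
to $\Theta=U(y_k)T(f_R)\Omega$ with $f_R=f_{e_1,R,7R}$. Hence
$$\Big|\frac d{dt}\,\omega_0(b(t))\Big|=2\,|{\rm Im}(\Theta,b(t)\Omega)|
\leq2\sum_{E\in2^\ZZ}\|P_E\Theta\|\;\|P_Eb(t)\Omega\| .$$
Energy zero does not contribute, since its eigenspace is $\CC\Omega$ and
$(\Theta,\Omega)\,\omega_0(b(t))$ is real.

Now $Rf_R(Rx)$ does not depend on $R$. So for every $N$ we have
$|\hat f_R(p)|\leq C_NR^s(1+Rp^0)^{-N}$ on $V_+$. Put
$\gamma=\Delta+\frac{s-1}2=s+1+\delta$ and choose $N>n+\gamma$. Lemma 2.2
applies to $b(t)$ by (\ref{uk}). Together with (\ref{T3}) and $R\geq1$,
it bounds the above sum by a constant times
$$R^{s-\gamma}\sum_{E\in2^\ZZ}(RE)^\gamma(1+RE)^{n-N}\leq
{\rm const}\cdot R^{-1-\delta}.$$
Integration over $0\leq t\leq R$ gives
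$|\omega'_{k+1}(m)-\omega'_k(m)|\leq{\rm const}\cdot R_k^{-\delta}$.
These bounds form a geometric series, and their constant does not involve
$\rho$. A norm limit of normal states is normal. \QED

\vskip2mm
Since $\rho$ need not contain any irreducible representation a priori, we
also need the following version of an argument in \cite{DHR1}.

\vskip2mm{\bf 2.4.~Lemma:} If $\lambda=\phi(\eps_\rho)\neq0$ for some
left inverse $\phi$, then $\rho$ contains an irreducible DHR endomorphism
with finite statistics.\vskip2mm

{\it Proof:} The map $\phi$ takes $\rho(A)'$ into $A'=\CC\eins$, and so
defines a state $\tau$ on $\rho(A)'$. Let $Q\in\rho(A)'$ be a projection
and $z$ as in (ii). Then $Qz=z\rho(Q)$, hence $\phi(Qz)=z\lambda Q$ by
(\ref{lambda}). The Schwarz inequality gives
$$\|\lambda Q\|^2\leq\tau(Q).$$
Choose $\eta>0$ such that the spectral projection $Q_\eta$ of
$\lambda^*\lambda$ for $[\eta,\infty)$ is nonzero. Every nonzero
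projection $Q\leq Q_\eta$ in $\rho(A)'$ has $\tau(Q)\geq\eta$, so at most
$1/\eta$ of them are mutually orthogonal. In particular one of them is
minimal. By (i) it equals $V_0V_0^*$ with an isometry
$V_0\in(\sigma,\rho)$, where $\sigma$ is irreducible.

The space $(\sigma,\rho)$ is a complex Hilbert space with scalar product
$V^*V'$. Left multiplication by $\lambda$ is a nonzero operator on it,
because $\lambda V_0\neq0$. Hence $V^*\lambda V\neq0$ for some isometry
$V\in(\sigma,\rho)$.

Let the unitaries $z$ and $z'$ transport $\rho$ and $\sigma$ into one
distant double cone, as in (ii). Then $\hat V=zVz'^*$ is localized in
that double cone. So it commutes with $V$ and is fixed by $\rho$.
Moreover $Vz=z\rho(V)$. It follows that
$Vz'V^*=V\hat V^*z=\rho(\hat V^*)\,z\,\rho(V)$, and
$$\phi(Vz'V^*)=\hat V^*z\lambda V=z'\,V^*\lambda V\neq0 .$$
The completely positive map $\phi(V\cdot V^*)$ is thus nonzero. Divided
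by $\tau(VV^*)$, it is a left inverse of $\sigma$ which does not
annihilate $z'$. By (\ref{lambda}), $\sigma$ has finite statistics. \QED

\vskip2mm
The statistics will be read off from the energy-momentum distribution of
the pair. For a local unitary $v$, consider the unit vector
$\Phi^v_k=u_k^*\alpha_{y_k}(v)\Omega$ and the function
$$F^v_k(x)=(\Phi^v_k,U(x)\Phi^v_k).$$
It is the Fourier transform of a probability measure on $V_+$. With
$Z_k=\alpha_{-y_k}\circ\chi_k$, formula (\ref{nat}) gives
\begin{equation}\label{F}
F^v_k(x)=\big(v\Omega,\;Z_k(z_x)\,z_x^*U(x)\,v\Omega\big).
\end{equation}
This leads to the central statement of the letter.

\vskip2mm{\bf 2.5.~Proposition:} Every DHR endomorphism $\rho$ contains
an irreducible one with finite statistics.\vskip2mm

{\it Proof:} We use the operators $z_x$ of Lemma 2.1 with $R=3r$, and
omit the superscript $v$ when $v=\eins$. By (\ref{nat}),
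$U(x)\Phi_k=z_xu_k^*\alpha_{y_k}(z_x^*)\Omega$. Therefore
$$\|U(x)\Phi_k-\Phi_k\|\leq\|z_x^*\Omega-\Omega\|+
\omega_k'\big((z_x-\eins)^*(z_x-\eins)\big)^{1/2}.$$
Let $x$ tend to $0$ along a coordinate axis. Then $z_x\to\eins$ strongly
in $A(O_{18r})$. On this algebra the normal states $\omega'_k$ converge
in norm, by Prop.\ 2.3. So the right side tends to zero uniformly in $k$.
The spectral measures of the vectors $\Phi_k$ thus have tight marginals,
and a subsequence converges weakly to a probability measure on $V_+$. Its
Fourier transform $F$ is the pointwise limit of the corresponding $F_k$,
and $F(0)=1$.

Suppose the assertion is false. By Lemma 2.4, every left inverse $\phi$
annihilates $\eps_\rho$. By (\ref{lambda}), $\phi(z_x)=0$ for all $x$ in
the nonempty open set
$$X=\{x:\ \|x\|<3r,\ \ x^1-|x^0|>2r\},$$
because there $O_r+x$ is spacelike to $O_r$, and to its right.

For a local unitary $v$, let $\phi$ be any limit point, in the pointwise
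weak topology, of the maps $\Ad\alpha_{y_k}(v^*)\circ\chi_k$. If $a$ is
local, these automorphisms take $\rho(a)$ to $a$ for all large $k$. Hence
$\phi(\rho(a)m\rho(b))=a\phi(m)b$. This implies
$\phi(A(O))\subset A(O')'=A(O)$ for $O\supset O_r$, so $\phi$ is a left
inverse. As all these limit points annihilate $z_x$,
$$(v\Omega,Z_k(z_x)v\Omega)=
\omega_0\big(\alpha_{y_k}(v^*)\chi_k(z_x)\alpha_{y_k}(v)\big)\to0
\qquad(x\in X).$$
The vectors $v\Omega$ are dense in the unit sphere, by irreducibility and
Kaplansky's density theorem. By polarization, $Z_k(z_x)\to0$ weakly. Then
(\ref{F}) shows that $F$ vanishes on $X$.

But $F$ is the boundary value of a function analytic in the forward tube.
Vanishing on an open set, it vanishes identically. This contradicts
$F(0)=1$. \QED

\vskip2mm
The conflict between infinite statistics and a conjugate state of
positive energy, used in the last step, goes back to \cite{DHR2}. So does
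the idea of deriving the spectrum condition from the energy of a neutral
pair, which we use next.

\vskip2mm{\bf 2.6.~Proposition:} If $\rho$ is irreducible, there is a
continuous unitary representation $U_\rho$ of the translations, with
spectrum in $V_+$, such that
$\Ad U_\rho(x)\circ\rho=\rho\circ\alpha_x$.\vskip2mm

{\it Proof:} By Lemma 2.1 with $R\geq\max(r,\|x\|)$, the unitary
$z_x^*U(x)$ has the required adjoint action, which determines it up to a
phase. Along each coordinate axis we obtain a continuous projective
representation of $\RR$, and we lift it to a one-parameter group. For
spatial $y$, formula (\ref{nat}) with $u=z_y$ reads
$\alpha_x(z_y)z_x=\alpha_y(z_x)z_y$. This says that $z_x^*U(x)$ and
$z_y^*U(y)$ commute. So the one-parameter groups combine into a
representation $U_\rho$. We adjust the phases of the $z_x$ so that
$z_x=U(x)U_\rho(x)^*$ for all $x$. This does not affect (\ref{F}).

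For local $a$ and $m$ and large $k$, we have
$Z_k(\alpha_{y_k}(a))=\rho(a)$, and $\alpha_{y_k}(a)$ commutes with $m$.
So the weak limit points of $Z_k(m)$ lie in $\rho(A)'=\CC\eins$. By
Prop.\ 2.3, $Z_k(m)\to\psi(m)\eins$ weakly. Thus (\ref{F}) converges to
$$G(x)\,(\Phi,U_\rho(x)\Phi),\qquad G(x)=\psi(z_x),\quad\Phi=v\Omega .$$
The function $G$ is continuous because $\psi$ is locally normal. By
L\'evy's continuity theorem, the limit is the Fourier transform of a
probability measure on $V_+$. By the same theorem this extends to all
unit vectors $\Phi$. Letting the spectral measure of $\Phi$ concentrate
at a point $p$ of the spectrum of $U_\rho$, it extends to $G(x)e^{ipx}$.

Hence $G$ is the Fourier transform of a probability measure, and any
point $q$ of its support satisfies $p+q\in V_+$ for all such $p$. We
replace $U_\rho(x)$ by $e^{iqx}U_\rho(x)$. \QED

\vskip2mm
For an arbitrary $\rho$, choose a maximal orthogonal family of minimal
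projections in $\rho(A)'$ whose subrepresentations have finite
statistics. If their sum were not $\eins$, then (i) and Prop.\ 2.5,
applied to the complement, would enlarge the family. We have proved

\vskip2mm{\bf 2.7.~Corollary:} Assume (T1)--(T3). Every representation
satisfying the DHR criterion is a direct sum
$$\pi\simeq\bigoplus_i\rho_i$$
of irreducible DHR endomorphisms with finite statistics. Each $\rho_i$,
and hence $\pi$, is translation covariant with energy-momentum spectrum
in $V_+$.

\section{Comments}
Finite statistics, translation covariance and positivity of the energy
usually enter the theory of localizable charges as selection criteria in
addition to localizability. By Cor.\ 2.7 all three are consequences of
(T1)--(T3). Every sector has a conjugate, and no DHR representation has a
continuous part in its decomposition. For $s\geq2$, the vacuum Hilbert
space of the field algebra of \cite{DR} contains every sector with finite
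statistics. Under our hypotheses its multiples therefore contain all DHR
representations.

Conditions (T1) and (T2) express in terms of unitaries that $T_{0\mu}$
are observable densities for the generators of the translations. They
follow from the usual infinitesimal statement when $T$ and the Wightman
fields generating the net obey linear energy bounds, as free fields in
four dimensions do. Indeed, by the commutator theorems of \cite{DF},
$T(f)$ and $Pe-T(f_{e,R,L})$ are then essentially self-adjoint. The
former commutes strongly with the fields spacelike to the support of $f$,
and the latter with the fields in $O_{L-R}$. Duality gives (T1), and the
Trotter formula gives (T2).

For a tempered $T$, condition (T3) restricts only the weight of massless
or arbitrarily light excitations. If $T$ scales with its canonical
dimension, then $\Delta=s+1$ and $\delta=\frac{s-1}2$. The same bound is
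expected whenever the long distance behaviour is that of a scale
invariant theory, whatever happens at finite scales. In four dimensions
we need only $\Delta>3$, against the canonical value $4$. Lemma 2.2 is
essential here. With the trivial bound $\|P_Eb\Omega\|\leq\|m\|$ in its
place, the proof would require $\Delta>s+1$ and would miss the canonical
value in every dimension.

For $s=1$ the canonical value and the threshold coincide, and the strict
inequality cannot be relaxed. Consider the two-dimensional net generated
by two chiral stress-energy tensors with $c=1$. It satisfies Haag duality
because the chiral net is strongly additive \cite{X}. The unitaries
$\exp iT(f)$ implement diffeomorphisms of the light rays, so (T1) and
(T2) hold, and the bound in (T3) holds with $\Delta=2$. Yet the continuum
sectors studied in \cite{RT} have infinite statistics \cite{C}. In the
proof of Prop.\ 2.3, each step is then bounded only by a constant, and
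the series is no longer summable.

We have not shown that (T3) is necessary for $s\geq2$, and we do not know
whether it can be dropped there. The essential self-adjointness in (T1)
is an assumption beyond the Wightman axioms. Finally, Lemma 2.2 uses that
the charges fit into bounded regions. Our result therefore does not cover
the charges localized only in spacelike cones, which \cite{BF} treats in
the presence of a mass shell, nor electric charges.

\end{document}
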